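\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The kernel of monodromy for odd-dimensional hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which loops of smooth hypersurfaces in $\CP^4$ have monodromy isotopic to the identity, and do the same in every odd dimension $n\geq 3$. In each degree $d\geq 3$ these loops form the normal closure of two explicit elements, and not of any single element.
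\end{abstract}
\maketitle

\section{Introduction}

Fix an odd integer $n\geq 3$ and an integer $d\geq 3$, and let $X\subset\CP^{n+1}$ be the Fermat hypersurface of degree $d$. Write $\Mon$ for the fundamental group, based at $X$, of the space $\cU$ of smooth hypersurfaces of degree $d$. Transporting $X$ around loops defines a homomorphism
$$\alpha:\Mon\longrightarrow\MCG:=\pi_0\mathrm{Diff}^+(X).$$

For $n=3$ the image of $\alpha$ was found by Randal-Williams \cite[Theorem A]{RW}, building on Beauville \cite{Bea} and Kreck--Su \cite{KS}. It is a central extension of a group $\Aut(\pi_3(X),\lambda,\mu)$ of isometries by a quotient of $\Theta_7$. Chen \cite{Chen} has since identified it with the group of mapping classes which extend over $\CP^4$. This leaves the kernel. Carlson and Toledo \cite{CT} proved that the kernel of the action on $H_n(X;\Z)$ is large, and L\"onne \cite{Lon} gave a presentation of $\Mon$, but we know of no previous description of $\Ker(\alpha)$. Our goal is to give one, for all $n$ and $d$ as above.

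A \emph{meridian} is an element of $\Mon$ which goes once positively around the discriminant at a smooth point. Its monodromy is a Dehn twist. In \eqref{eq:tree} we will write down, in terms of L\"onne's generators, seven meridians $c,a_1,a_2,a_3,a_4,b_3,b_4$. They satisfy the Artin relations of the tree in which $c$ is joined to each $a_i$, and $b_i$ is joined to $a_i$ for $i=3,4$. Put
$$a_0:=(ca_2a_3c)\,a_1\,(ca_2a_3c)^{-1},\qquad z:=(a_2c)^6,\qquad y:=(a_2ca_3b_3)^{10}.$$
Let $\nu$ be the order in $\MCG$ of the Milnor sphere $\Sigma_{\mathrm{Milnor}}\in\Theta_{2n+1}$, considered as a diffeomorphism supported in a disc. Our convention is $[g,h]=ghg^{-1}h^{-1}$.

\begin{MainThm}\label{thm:A}
Let $n\geq 3$ be odd and $d\geq 3$.
\begin{enumerate}
\item[(i)] $\Ker(\alpha)$ is the normal closure of $[a_1,a_0]$, $[a_0,a_4]$, $yz^{-3}$ and $z^\nu$.
\item[(ii)] It is also the normal closure of the two elements $[a_1,a_0]\,z^\nu$ and $[a_0,a_4]\,yz^{-3}$.
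\item[(iii)] It is not the normal closure of one element.
\end{enumerate}
\end{MainThm}

These words depend on $n$ and $d$ only through $\nu$. For $n=3$ this number follows from the calculations of Kreck and Su (see \cite[Lemma 2.2]{RW}):
$$\nu=\left\{\begin{array}{ll}1& d\equiv 2,4,6,10,12,14 \bmod 16\\ 2& d\equiv 3,5,8,11,13\bmod 16\\ 4& d\equiv 0,1,7,9,15\bmod 16\end{array}\right\}\cdot\left\{\begin{array}{ll}1&7\nmid d\\ 7&7\mid d\end{array}\right\}.$$
So for threefolds both the image and the kernel of $\alpha$ are now explicit.

Most of the work goes into understanding the quotient by the two commutators. Put $\Pi:=H_{n+1}(\CP^{n+1},X;\Z)$, which is $\pi_3(X)$ when $n=3$. A meridian has a vanishing class $\pm v\in\Pi$ and acts on $\Pi$ by a transvection $T_v$. Let $\St(\Pi)$ be the group with a generator $t_v=t_{-v}$ for each vanishing class $v$, and relations $t_vt_wt_v^{-1}=t_{T_vw}$. Let $\rho\in\St(\Pi)$ be the product, in order, of the generators given by a Lefschetz pencil.

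\begin{MainThm}\label{thm:B}
Let $Q$ be the quotient of $\Mon$ by the normal closure of $[a_1,a_0]$ and $[a_0,a_4]$.
\begin{enumerate}
\item[(i)] The element $\rho$ is central, and sending a meridian of class $v$ to $t_v$ defines an isomorphism $Q\cong\St(\Pi)/\langle\rho\rangle$.
\item[(ii)] The kernel of the action of $Q$ on $\Pi$ is central, and is generated by $z$ and $y$.
\end{enumerate}
\end{MainThm}

\begin{remark}
We will see that $\alpha(z)=\Sigma_{\mathrm{Milnor}}^{\pm1}$ and $\alpha(y)=\alpha(z)^3$. So for $n=3$, Theorem \ref{thm:B} also gives a new proof that the kernel of $\mathrm{Im}(\alpha)\to\Aut(\pi_3(X))$ consists of the classes supported in a disc \cite[Theorem A (ii)]{RW}. It needs no cobordism calculations. We do not evaluate $\nu$ for $n>3$, and we prove nothing for $n=1$ or $n$ even.
\end{remark}

\noindent\textbf{Strategy.} We first show that in $Q$ a meridian depends only on its vanishing class, by adding L\"onne's generators one at a time. Section \ref{sec:add} proves that, once the lattice is large enough, adding a generator requires no new relation. Section \ref{sec:pham} starts the induction, which is where the two commutators are needed, and carries it out. This makes $Q$ a central extension of its image in $\Aut(\Pi)$. In Section \ref{sec:centre} we find generators for the central kernel, using the theorem of Brendle, Margalit and Putman \cite{BMP} on the integral Burau representation. The global input there is that a Lefschetz pencil kills the one generator which does not come from a braid group. In Section \ref{sec:proof} we identify $\alpha(z)$ and $\alpha(y)$ with Brieskorn spheres.

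Several ideas are borrowed. Lemma \ref{lem:free} adapts the usual proof that $K_2$ is central in the Steinberg group \cite[\S5]{Mil}, and the gluing in Proposition \ref{prop:step} follows van der Kallen \cite{vdK}. Adding one twist at a time is familiar for surfaces, for instance from Calderon--Salter \cite{CS}. Digne and Kassel \cite{DK} have compared Artin groups with symplectic Steinberg groups, and the braids $z$ and $y$ occur in their work too.

\section{Recollections}

\subsection{Skew lattices}
A \emph{lattice} is a finitely generated free abelian group $V$ with an alternating form and a function $q:V\to\Z/2$ satisfying $q(v+w)=q(v)+q(w)+\ip vw$. Direct sums of lattices are orthogonal unless we are merely adjoining a basis vector. Put
$$\Delta(V):=\{v: q(v)=1,\ \ip vV=\Z\},\qquad T_v(x):=x+\ip vx v.$$
Two vectors are \emph{adjacent} if they pair to $\pm1$. A \emph{chain} is a sequence $v_1,\dots,v_k$ with $q(v_i)=1$, $\ip{v_{i+1}}{v_i}=1$, and all other pairs orthogonal. The lattice with a chain as basis is $A_k$, and $E_6$ is defined similarly.

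Unimodular lattices are classified by their rank and Arf invariant. Let $H$ be the one of rank $2$ and Arf invariant $0$, and put $M_{2k}:=H^{k-1}\oplus A_2$, so that $M_4\cong A_4$ and $M_6\cong E_6$. For $k\geq2$, every vector of $M_{2k}$ lies in a copy of $H$, whose complement is then $M_{2k-2}$.

Call $S\subset\Delta(V)$ \emph{complete} if it spans $V$, is connected under adjacency, and its orbit under $\langle T_s:s\in S\rangle$ contains six vectors forming an $E_6$ diagram.

\begin{theorem}[Janssen {\cite[\S\S2--4]{Jan}}]\label{thm:Jan}
Let $S\subset\Delta(V)$ span $V$ and be connected. Then $S$ lies in one orbit of $\langle T_s:s\in S\rangle$, and this orbit contains every $v\in\Delta(V)$ which is congruent modulo $2V$ to one of its elements. If $S$ is complete then the orbit is $\Delta(V)$.
\end{theorem}

If $V=A_4\oplus W$ and $w\in W$, then one of $v_1+w$ and $v_1+v_3+w$ has $q=1$, and it is adjacent to $v_2$ or $v_4$. So a connected set containing the chain $v_1,\dots,v_4$ can be enlarged to a connected spanning set by such vectors. In the same way, every lattice containing $E_6$ has a complete basis extending that of $E_6$.

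Let $\St(V)$ be the group with generators $t_v=t_{-v}$ for $v\in\Delta(V)$, and relations $t_vt_wt_v^{-1}=t_{T_vw}$. It acts on every lattice containing $V$, and an element acting trivially on $V$ is central. Orthogonal vectors give commuting generators. Adjacent vectors give generators which \emph{braid}, that is, satisfy $ghg=hgh$. A \emph{lift} of $V$ to a group $Q$ is a homomorphism $\St(V)\to Q$, and we write $t_v$ for the images of the generators too. Two lifts which agree on a complete set are equal.

\begin{theorem}\label{thm:BMP}
Let the braid group $B_k$ act by $T_{v_1},\dots,T_{v_{k-1}}$ on $A_{k-1}$ if $k$ is odd, and on a unimodular lattice of rank $k$ containing $A_{k-1}$ as a summand if $k$ is even.
\begin{enumerate}
\item[(i)] \textup{(\cite[Theorem C and the remark after it]{BMP})} For $k\geq5$ the kernel is the normal closure of $(\sigma_1\sigma_2)^6$ and $(\sigma_1\sigma_2\sigma_3\sigma_4)^{10}$.
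\item[(ii)] \textup{(A'Campo \cite{AC})} For $k$ odd, the image of the pure braid group is the level $2$ subgroup of $\Sp(A_{k-1})$.
\end{enumerate}
\end{theorem}

\subsection{Vanishing cycles of hypersurfaces}\label{sec:van}
There is an exact sequence
$$0\longrightarrow\Z/d\{\eta\}\longrightarrow\Pi\longrightarrow H_n(X;\Z)\longrightarrow0,$$
where $\eta$ is the class of a linear subspace. The group $H_n(X;\Z)$ is free of rank $2g$, where $d(2g+1)=(d-1)^{n+2}+1$; in particular $g\geq5$. We pull back the intersection form to $\Pi$, with the sign for which a meridian of class $v$ acts by $T_v$. All meridians are conjugate, they generate $\Mon$, and their classes generate $\Pi$ (see \cite{Lam}). Since $\Pi=H_{n+1}(\CP^\infty,X;\Z)$ and $H^1(X;\Z)=0$, the action of $\Mon$ on $\Pi$ factors through $\alpha$.

Let $X_\infty$ be the section of $X$ by the hyperplane $z_0=0$, and put $V:=H_n(X\setminus X_\infty;\Z)$. There is a natural map $V=H_{n+1}(\mathbb C^{n+1},X\setminus X_\infty;\Z)\to\Pi$. The fundamental group $\Mon^\circ$ of the space of smooth hypersurfaces transverse to $z_0=0$ acts on $V$ and surjects onto $\Mon$.

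Put $I:=\{1,\dots,d-1\}^{n+1}$. Write $i\prec j$ if $j-i\in\{0,1\}^{n+1}\setminus\{0\}$, and call $i,j$ \emph{neighbours} if $i\prec j$ or $j\prec i$.

\begin{theorem}[Pham \cite{Pham}, L\"onne \cite{Lon}]\label{thm:Lon}
Let $F$ be a suitable linear perturbation of $z_1^d+\dots+z_{n+1}^d$. The fundamental group of the set of regular values of $F$ is freely generated by meridians $\sigma_i$, $i\in I$, with the following properties. Their vanishing cycles $v_i$ form a basis of $V$, with $\ip{v_j}{v_i}=1$ if $i\prec j$ and $\ip{v_j}{v_i}=0$ if $i,j$ are not neighbours. In $\Mon$:
\begin{enumerate}
\item[(i)] $\sigma_i$ and $\sigma_j$ braid if $i,j$ are neighbours, and commute otherwise;
\item[(ii)] if $i,j,k$ are pairwise neighbours, then $\sigma_k$ commutes with that one of $\sigma_i\sigma_j\sigma_i^{-1}$ and $\sigma_i^{-1}\sigma_j\sigma_i$ whose class is orthogonal to $v_k$.
\end{enumerate}
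\end{theorem}

Item (ii) is L\"onne's triangle relation, and the overall sign of the form is arranged by reversing $I$ if necessary. We will not need his other relations. We make $V$ a lattice by setting $q(v_i)=1$.

\begin{lemma}\label{lem:normal}
Conjugation by an element of $\Mon^\circ$ takes each $\sigma_i$ to some $w\sigma_jw^{-1}$, with $w$ a word in the $\sigma$'s. Hence the $\sigma_i$ generate $\Mon$, and $V\to\Pi$ is onto.
\end{lemma}
\begin{proof}
Consider pairs $(F,t)$, where $F$ is a Morse polynomial of degree $d$ with nonsingular leading form and distinct critical values, and $t$ is a regular value. The fundamental group of this space surjects onto $\Mon^\circ$. Forgetting $t$ is a fibre bundle whose fibres are punctured planes, and its monodromy permutes the punctures.
\end{proof}

For $A\subset\{1,\dots,n+1\}$, write $\sigma_A$ and $v_A$ for the generator and class whose index has entries $2$ on $A$ and $1$ elsewhere. Thus $\ip{v_B}{v_A}=1$ for $A\subsetneq B$. The meridians of the introduction are
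\begin{equation}\label{eq:tree}
\begin{gathered}
c=\sigma_{12},\quad a_1=\sigma_1,\quad a_2=\sigma_2,\quad b_3=\sigma_3,\quad b_4=\sigma_4,\\
a_3=c\sigma_{123}c^{-1},\quad a_4=c\sigma_{124}c^{-1}.
\end{gathered}
\end{equation}
Their Artin relations follow from Theorem \ref{thm:Lon}.

\section{Adding a vanishing cycle}\label{sec:add}

The goal of this section is Proposition \ref{prop:step}, which extends a lift over one more generator. Here $Q$ is any group and $V$ any lattice, and we write $g\cdot h:=ghg^{-1}$.

\subsection{Heisenberg groups}
Let $e\in V$ have $q(e)=0$ and $\ip eV=\Z$. For $w\in e^\perp$ and $k\equiv q(w)\bmod 2$, define an isometry
$$E(w,k)(x):=x+\ip ex w+\ip wx e+k\ip ex e.$$
Then
$$E(w,k)E(w',k')=E(w+w',k+k'+\ip w{w'}),\qquad T_{w+e}T_w^{-1}=E(w,1).$$
For $W\subset e^\perp$ let $\cH(W)$ be the group of the $E(w,k)$ with $w\in W$. It depends only on $W+\Z e$. If $W\cap\Z e=0$ it is a central extension of $W$ by $\zeta:=E(0,2)$, with commutators $\zeta^{\ip w{w'}}$.

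Given a homomorphism $\chi:\cH(W)\to Q$, call a pair $(\sigma,v)\in Q\times(W+\Z e)$ \emph{compatible} if $\sigma\cdot\chi(E(w,k))=\chi(E(T_vw,k))$ for all $w,k$. Conjugating one compatible pair by another gives a compatible pair.

\begin{lemma}\label{lem:rad}
Let $U$ be a lattice containing $E_6$, and let $e$ lie in its radical, with $q(e)=0$. For $w\in\Delta(U)$ put $X_w:=t_{w+e}t_w^{-1}\in\St(U)$, and let $\cN$ be the normal subgroup formed by products of the $X_w^{\pm1}$.
\begin{enumerate}
\item[(i)] The element $\zeta:=t_{w+e}t_{w-e}t_w^{-2}$ is central and independent of $w$, and $w\mapsto X_w$ extends to a surjective homomorphism $U/\Z e\to\cN/\langle\zeta\rangle$.
\item[(ii)] If $U=W\oplus\Z e$, then the action on $W\oplus H$, where $e$ is a basis vector of $H$, identifies $\cN$ with $\cH(W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $\zeta$ acts trivially on $U$, so it is central, and so by transitivity it does not depend on $w$. It follows that $X_{w+e}=\zeta X_w$. The element $X_x$ acts by $v\mapsto v+\ip xv e$. So modulo $\zeta$ we have $X_x\cdot X_v\equiv X_v$ and $X_x\cdot t_v\equiv X_v^{\ip xv}t_v$. Thus $\cN/\langle\zeta\rangle$ is abelian, and $X_{T_vx}\equiv X_xX_v^{\ip vx}$.

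Take a complete basis $S$, and define $U\to\cN/\langle\zeta\rangle$ by $s\mapsto X_s$. By the last formula this commutes with each $T_s$. So it sends every $w\in\Delta(U)$ to $X_w$, and it kills $e$. In (ii), $X_w$ acts as $E(w,1)$ and $\zeta$ as $E(0,2)$, so the claim follows from (i).
\end{proof}

\begin{lemma}\label{lem:heis}
Let $W^+\subset e^\perp$ meet $\Z e$ trivially. Suppose that, as abelian groups, $W^+=W\oplus\Z s$ and $W=W_0\oplus\Z a$, where
$$q(s)=q(a)=1,\qquad \ip s{W_0}=0,\qquad\ip sa=1,\qquad\ip{W_0}a=\Z.$$
Let $\chi:\cH(W)\to Q$ be a homomorphism and $(\sigma_a,a)$ a compatible pair. Suppose that $\sigma\in Q$ braids with $\sigma_a$ and commutes with $\chi(\cH(W_0))$. Then $\chi$ extends to $\cH(W^+)$ so that $(\sigma,s)$ and $(\sigma_a,a)$ are compatible. A compatible pair $(\sigma',v)$ remains so if $v\in W_0$ and $\sigma'$ commutes with $\sigma$.
\end{lemma}
\begin{proof}
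Write $\zeta$ also for $\chi(\zeta)$, and put $X:=\chi(E(a,1))$, $Y:=\sigma\cdot X$ and $Z:=X^{-1}Y$. The element $\zeta$ commutes with $X$ and $\sigma$, hence with $Y$ and $Z$. Choose $h=\chi(E(w,k))$ with $w\in W_0$ and $\ip wa=1$. Then $\sigma_a\cdot h=X^{-1}h$, so
$$X=h(\sigma_a\cdot h)^{-1},\qquad Y=h(\sigma\sigma_a\cdot h)^{-1}.$$
As $\sigma_a\sigma\sigma_a\cdot h=\sigma\sigma_a\cdot h$, we get
$$\sigma_a\cdot Y=(\sigma_a\cdot h)(\sigma\sigma_a\cdot h)^{-1}=Z.$$
So $Z=\sigma_a\sigma\cdot X$. Since $\sigma_a\cdot X=X$, the braid relation gives $\sigma\cdot Z=Z$.

Conjugating by $\sigma$ shows that $X$ and $Y$ have the same commutators with elements of $\chi(\cH(W_0))$. Hence $Z$ commutes with this group, and $[h,Y]=\zeta$. Conjugating the last equation by $\sigma_a$ gives $[X^{-1}h,Z]=\zeta$, so $[X^{-1},Z]=\zeta$.

These are the relations needed to extend $\chi$ by $E(s,1)\mapsto Z$, and then $E(a+s,1)\mapsto Y$. The formulas above show that $(\sigma,s)$ and $(\sigma_a,a)$ are compatible. The last claim holds because $\cH(W^+)$ is generated by $\cH(W)$ and its conjugate by $T_s$.
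\end{proof}

\begin{remark}\label{rem:conn}
Suppose that $W_0$ is spanned by a connected set of at least two vectors $v$, each belonging to a compatible pair $(\sigma_v,v)$ with $\sigma_v$ commuting with $\sigma$. Then $\sigma$ commutes with $\chi(\cH(W_0))$ as soon as it commutes with $\chi(E(\pm v,k))$ for one such $v$ and some $k$. Indeed, conjugating by the $\sigma_v$ produces such an element for every $v$, and $\zeta$ is a commutator of two of them.
\end{remark}

\begin{lemma}\label{lem:free}
Let $p\in\Delta(V)$ be adjacent to $e$, put $W:=\{e,p\}^\perp$, and let $\chi:\cH(W)\to Q$ be a homomorphism. Let $S\subset\Delta(W)$ be complete, with compatible pairs $(\sigma_v,v)$ for $v\in S$. Suppose that $S$ remains connected when adjacent vectors $v,w$ are only joined if $\sigma_v$ and $\sigma_w$ braid.

If some $\tau\in Q$ commutes with all $\sigma_v$ and braids with $\chi(E(v_0,1))\sigma_{v_0}$ for some $v_0\in S$, then there is a lift of $e^\perp$ with $t_v=\sigma_v$ for $v\in S$ and $t_{v_0+e}=\chi(E(v_0,1))\sigma_{v_0}$.
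\end{lemma}
\begin{proof}
For $v\in\Delta(W)$ put $X_v:=\chi(E(v,1))$ and
$$t_v:=(X_v\tau X_v)^{-1}\tau X_v\tau.$$
Then $\sigma_w\cdot t_v=t_{T_wv}$ for $w\in S$. As $\sigma_{v_0}$ commutes with $\tau$ and $X_{v_0}$, the assumed braid relation says exactly that $t_{v_0}=\sigma_{v_0}$.

Suppose $v,w\in S$ are joined. Then $\sigma_v\sigma_w$ conjugates $\sigma_v$ to $\sigma_w$ and sends $v$ to $\pm w$, while $(\sigma_v\sigma_w)^3$ commutes with $\sigma_v$ and sends $v$ to $-v$. So $t_{\pm v}=\sigma_v$ for all $v\in S$. By Theorem \ref{thm:Jan} every pair $(t_v,v)$ is a conjugate of $(\sigma_{v_0},v_0)$ by a word in the $\sigma_w$. Hence $t$ is a lift of $W$, and all pairs $(t_v,v)$ are compatible.

We obtain a homomorphism $\cH(W)\rtimes\St(W)\to Q$. For $v\in\Delta(W)$ and $k\in\Z$ we have $T_{v+ke}=E(kv,k^2)T_v$. The elements $E(kv,k^2)t_v$ therefore satisfy the relations of $\St(e^\perp)$, since $\cH(W)\rtimes\St(W)$ embeds in $\Aut(V)\times\St(W)$.
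\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
Let $V$ be obtained from a lattice $V'$ by adjoining a basis vector $s$ with $q(s)=1$, and put $V'':=V'\cap s^\perp$. Let $t$ be a lift of $V'$ to $Q$ and let $\sigma\in Q$. Suppose that
\begin{enumerate}
\item[(a)] $V''$ contains some $M\cong M_8$, and there is an $e_0\in V'\cap M^\perp$ with $q(e_0)=0$ and $\ip s{e_0}=1$;
\item[(b)] $\sigma$ commutes with $t_v$ for all $v\in\Delta(V'')$;
\item[(c)] $\sigma$ braids with $t_a$ for some $a\in\Delta(V')$ with $\ip sa=1$ and $\ip a{V''}=\Z$.
\end{enumerate}
Then $t$ extends to a lift of $V$ with $t_s=\sigma$. If $V'$ contains $M_{10}$ then \textup{(a)} follows from \textup{(c)}.
\end{proposition}
\begin{proof}
We begin with the last claim. On $M_{10}$ the functional $\ip s-$ is represented by a vector, which lies in a copy of $H$. Let $M$ be the complement of this copy in $M_{10}$. It suffices to find $e_0\in V'\cap M^\perp$ with $q(e_0)=0$ and $\ip s{e_0}$ odd, as we can then correct it by an even vector. If $\ip s-$ is nonzero modulo $2$ on $H$, take a standard basis vector of $H$. Otherwise take a vector orthogonal to $M_{10}$ which pairs oddly with $s$, and correct its value of $q$ by a vector of $H$.

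\smallskip\noindent\emph{Step 1: $\sigma$ braids with $t_{e_0+m}$ for every $m\in\Delta(M)$.} By (b) we may move $a$ by transvections in $\Delta(V'')$. Choose a copy of $H$ in $M$ orthogonal to $a$, with standard basis $e,f$. The group $\cH(V''\cap e^\perp)$ is generated by the elements $T_{w+e}T_w^{-1}$ with $w\in\Delta(V''\cap e^\perp)$, so we may use it, and likewise the corresponding group for $f$. As $\ip a{V''}=\Z$, the latter moves $a$ to $a+f$. The former acts transitively on
$$\{a'\in a+V'': q(a')=1,\ \ip e{a'}=1\},$$
because if $a'$ and $a'+w$ lie in this set then $E(w,-\ip w{a'})$ takes one to the other. This set contains $a+f$ and $e_0+e+f$. Finally, $\St(M)$ is transitive on $\Delta(M)$.

\smallskip\noindent\emph{Step 2: for each primitive $e\in M$ with $q(e)=0$ there is a lift $t^e$ of $e^\perp$ which agrees with $t$ on $\Delta(e^\perp\cap V')$ and has $t^e_s=\sigma$.} Choose $p\in\Delta(M)$ adjacent to $e$, and put $W:=\{e,p\}^\perp$. Then $W\cap M\cong E_6$. Extend its standard basis to a complete basis $S$ of $W\cap V''$, and let $m$ be one of the standard basis vectors.

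Lemma \ref{lem:rad} gives $\chi:\cH(W\cap V')\to Q$, with all pairs $(t_w,w)$ compatible. By (b), $\sigma$ commutes with $\chi(\cH(W\cap V''))$. So by Step 1 and Lemma \ref{lem:heis}, with $a=e_0+m$, we can extend $\chi$ to $\cH(W)$. Now apply Lemma \ref{lem:free} to the set $S\cup\{a,s\}$, with $\tau=t_p$ and $v_0=m$. The resulting lift agrees with $t$ on $S\cup\{a,m+e\}$, which is complete in $e^\perp\cap V'$.

\smallskip\noindent\emph{Step 3: any two of these lifts $t^e$, $t^{e'}$ agree on $\Delta(U)$, where $U:=\{e,e'\}^\perp$.} We have $M\cap e^\perp\cong E_6\oplus\Z e$, and any vector of $E_6$ is orthogonal to a copy of $A_4$. So $U\cap M$ contains a chain $m_1,\dots,m_4$. Together with $m_1+e_0$ and $s$ it forms an $E_6$ diagram. Enlarge this to a complete set in $U$ by adding elements of $\Delta(U\cap V')$. The two lifts agree on this set.

\smallskip\noindent\emph{Step 4: gluing.} Any four vectors of $V$ are orthogonal to some $e$ as in Step 2. Indeed their common orthogonal in $M$ is a summand of rank at least $4$, and a quadratic form over $\mathbb F_2$ in at least three variables has a nontrivial zero.

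Given $v\in\Delta(V)$, choose $b$ with $\ip vb=1$ and $e$ orthogonal to $v$ and $b$, and put $t_v:=t^e_v$. If $(b',e')$ is another choice, take $e''$ orthogonal to $v,b,b'$. Then Step 3 gives $t^e_v=t^{e''}_v=t^{e'}_v$. To check the relation $t_vt_wt_v^{-1}=t_{T_vw}$, use one $e$ which is orthogonal to $v$, $w$ and a choice of $b$ for each. By Step 2 this lift extends $t$ and has $t_s=\sigma$.
\end{proof}

\section{Meridians are determined by their classes}\label{sec:pham}

From now on $Q$ is the group of Theorem \ref{thm:B} and $V$ is the lattice of Section \ref{sec:van}. For $J\subset I$ let $V_J$ be the span of the $v_j$ with $j\in J$. Call $J$ \emph{good} if $V_J$ has a lift to $Q$ with $t_{v_j}=\sigma_j$ for all $j\in J$. The goal of this section is to show that $I$ is good, and that the lift descends to $\Pi$.

Suppose $x\notin J$, and that the set $L$ of its neighbours in $J$ has an element $o$ which is a neighbour of all the others. Let $C$ consist of the $v_j$ with $j\in J\setminus L$, and of the vectors $v_o\pm v_k$ with $k\in L\setminus\{o\}$, the sign being chosen to make them orthogonal to $v_x$. Then $C$ spans $V_J\cap v_x^\perp$. By Theorem \ref{thm:Lon} each of its elements is the class of a meridian in $\langle\sigma_j:j\in J\rangle$ which commutes with $\sigma_x$. So Theorem \ref{thm:Jan} and Proposition \ref{prop:step}, with $a=\pm v_o$, give:
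\begin{equation}\label{eq:add}
\parbox{0.8\textwidth}{\emph{If $J$ is good and connected, $V_J$ contains $M_{10}$, and $C$ is complete in $V_J\cap v_x^\perp$, then $J\cup\{x\}$ is good.}}
\end{equation}

\subsection{Using the two commutators}
Write $*$ for the subset $1234$. Put $e:=v_1-v_2$ and
$$J_0:=\{\emptyset,1,2,3,4,12,123,124,*\}.$$
Then $e$ is orthogonal to $V_{J_0}$ and adjacent to $v_{134}$.

\begin{lemma}\label{lem:base}
There is a homomorphism $\chi:\cH(V_{J_0})\to Q$ with $\chi(E(v_2,1))=\sigma_1\sigma_2^{-1}$, for which all pairs $(\sigma_j,v_j)$ with $j\in J_0$ are compatible.
\end{lemma}
\begin{proof}
The meridians $(x_1,x_2,x_3,x_4):=(a_2,c,a_3,b_3)$ have as classes the chain
$$(w_1,w_2,w_3,w_4):=(v_2,\ v_{12},\ v_{123}-v_{12},\ -v_3).$$
Put $X_1:=a_1a_2^{-1}$ and $X_{i+1}:=x_ix_{i+1}\cdot X_i$. The Artin relations give the well-known formulas (compare \cite{PV})
\begin{equation}\label{eq:wada}
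x_{i+1}\cdot X_i=X_iX_{i+1},\qquad x_i\cdot X_{i+1}=X_i^{-1}X_{i+1},\qquad x_j\cdot X_i=X_i\ \text{ otherwise}.
\end{equation}
Indeed, for $i=1$ the first two follow from $a_1$ and $a_2$ braiding with $c$. Conjugating by $x_1x_2x_3x_4$ gives them for all $i$, and gives the third for $j\geq i$. The remaining cases follow on writing $X_{i+1}=X_i^{-1}(x_{i+1}\cdot X_i)$.

We have $X_3=a_0a_3^{-1}$. So the relations defining $Q$ say that $X_3$ commutes with $X_1$ and with $a_4$.

Conjugating $[X_1,X_3]=1$ by $x_4$, and the result by $x_2$, gives $[X_1,X_4]=[X_2,X_4]=1$. Conjugating $[X_1,X_3]=1$ by $x_2$ shows that $X_2$ commutes with $X_1X_3$. Similarly $X_3$ commutes with $X_2X_4$. Hence
$$\zeta:=[X_1^{-1},X_2]=[X_3,X_2]=[X_3,X_4^{-1}].$$
The outer expressions show that $\zeta$ commutes with $X_4$ and $X_1$. Then
$$X_2\cdot\zeta=[\zeta^{-1}X_3,X_4^{-1}]=\zeta,\qquad X_3\cdot\zeta=[X_1^{-1},\zeta X_2]=\zeta.$$
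So $E(w_i,1)\mapsto X_i$ defines $\chi$ on $\cH(\langle w_1,\dots,w_4\rangle)$, and the pairs $(x_i,w_i)$ are compatible by \eqref{eq:wada}.

We now apply Lemma \ref{lem:heis} four times.

First take $\sigma=a_4$ and $a=w_2$. The element $a_4$ commutes with $X_1$, $X_3$ and $X_4=X_3^{-1}(x_4\cdot X_3)$, and these generate $\chi(\cH(W_0))$.

Next take $\sigma=b_4$ and $\sigma_a=a_4$. Remark \ref{rem:conn} applies to $w_1,\dots,w_4$, as $b_4$ commutes with $X_1$.

Next take $\sigma=\sigma_\emptyset$ and $\sigma_a=c$. The vectors
$$v_{123}-v_3,\quad v_{124}-v_{12},\quad v_{12}-v_2,\quad v_{123}-v_{12},\quad v_{124}-v_4$$
form a path under adjacency and span $W_0$. They are the classes of meridians $\sigma_A\cdot\sigma_B$ which commute with $\sigma$, and which together with $c$ generate the same group as the meridians treated so far. The element $\sigma$ also commutes with $(\sigma_1\cdot c)(\sigma_2\cdot c)^{-1}=[X_1,\sigma_2\cdot c]$, which has the form $\chi(E(\pm(v_{12}-v_2),k))$. So Remark \ref{rem:conn} applies.

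Finally take $\sigma=\sigma_*$ and argue in the same way, adding $v_2-v_\emptyset$ to the list. It is adjacent to $v_{12}-v_2$. The pair $(\sigma_1,v_1)$ is compatible because $\sigma_1=X_1\sigma_2$.
\end{proof}

\subsection{The induction}

\begin{theorem}\label{thm:good}
The set $I$ is good.
\end{theorem}
\begin{proof}
\emph{Step 1: subsets of $\{1,2,3,4\}$.} We add to $J_0$ first $x=134$, then $234$, and then the remaining pairs. Take $o=*$, and write $\tilde v_k:=v_*+v_k$ for $k\subsetneq x$.

We check that $C$ is complete each time. The vector $\tilde v_\emptyset$ is adjacent to all other $v_*\pm v_k\in C$. If $j$ is not a neighbour of $x$ then $v_j$ is adjacent to $\tilde v_i$ for any element $i$ of $x\setminus j$. So $C$ is connected. With $\{i,j,k,l\}=\{1,2,3,4\}$, an $E_6$ diagram in its orbit is given by the following path, with the indicated vector attached to its middle:
$$\begin{array}{lll}
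x=ijk: & \tilde v_j-v_{ikl},\ \tilde v_j,\ v_l,\ \tilde v_i,\ \tilde v_i-v_{jkl}; & \tilde v_k,\\[2pt]
x=ij: & v_{ikl},\ \tilde v_j,\ \tilde v_\emptyset,\ \tilde v_i,\ v_{jkl}; & v_*-v_{ijl}+v_k.
\end{array}$$
In the first row we take $\{ikl,jkl\}=\{123,124\}$.

Next we show that $V_{J_0\cup\{134\}}\cong M_{10}$. It is the sum of $\langle v_\emptyset,v_*\rangle\cong A_2$ and the span of the vectors $v_A-v_\emptyset-v_*$ for the other $A$. These have $q=0$ and the same pairings as the $v_A$. The four given by singletons are mutually orthogonal, and pair unimodularly with those given by $12,123,124,134$. So they span $H^4$, as required. It follows that $V_{J_0}=W\oplus\Z e$, where $W:=V_{J_0}\cap v_{134}^\perp\cong M_8$.

For $x=134$ apply Lemma \ref{lem:free} in this copy of $M_{10}$, to the homomorphism of Lemma \ref{lem:base}, with $S=C$, $\tau=\sigma_{134}$ and $v_0=v_2$. The meridian of class $\tilde v_k$ is $\sigma_*\cdot\sigma_k=\sigma_k^{-1}\cdot\sigma_*$, and these two expressions show that the meridians braid along the edges used above. We get a lift of $V_{J_0}$ with the correct values on $C$ and on $v_1$. Then $\sigma_*=\sigma_1\cdot t_{\tilde v_1}=t_{v_*}$, and $\sigma_k=\sigma_*^{-1}\cdot t_{\tilde v_k}=t_{v_k}$. So $J_0$ is good.

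Proposition \ref{prop:step}, with $M=W$ and $e_0=e$, now shows that $J_0\cup\{134\}$ is good. From here on \eqref{eq:add} applies.

For the remaining steps, note that the subsets of a three-element set give an $E_6$ diagram
\begin{equation}\label{eq:cube}
v_i,\ v_{ij},\ v_j,\ v_{jk},\ v_k;\qquad v_{ijk}-v_{ik}+v_j.
\end{equation}

\smallskip\noindent\emph{Step 2: subsets of $\{1,\dots,n+1\}$.} For $r=5,\dots,n+1$ in turn, add the subsets $x$ with largest element $r$, in order of size. Then $L$ consists of the proper subsets of $x$. Take $o=\emptyset$ and write $\bar v_k:=v_k-v_\emptyset$. These vectors have the same pairings as the $v_k$, and for $j\notin L$ the vector $v_j$ is adjacent to $\bar v_k$ exactly when $j$ and $k$ are incomparable.

If $x=\{r\}$ then $C$ is clearly connected. Otherwise we join everything to $\bar v_r$.
\begin{itemize}
\item If $j\notin L$ then $v_j$ is adjacent to $\bar v_r$ when $r\notin j$, and to $v_{j\setminus r}$ when $r\in j$.
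\item If $k\neq x\setminus r$ then $\bar v_k$ is equal or adjacent to $\bar v_{k\cup r}$, which is equal or adjacent to $\bar v_r$.
\item If $k=x\setminus r$ then $\bar v_k$ is adjacent to $\bar v_i$ for $i\in k$ when $|k|\geq2$, and to $v_l$ for $l\in\{1,2,3,4\}\setminus x$ when $|k|=1$.
\end{itemize}
If $x$ omits some $l\leq4$, apply \eqref{eq:cube} to the subsets of $\{1,2,3,4\}$ containing $l$. If not, apply it to the $\bar v_k$. So $C$ is complete.

\smallskip\noindent\emph{Step 3: the rest of $I$.} Add the remaining $x\in I$ in order of their largest entry, and then of the sum of their entries. Let $x_r\geq3$ be a largest entry, and let $\epsilon_r$ be the $r$th unit vector. The set $J$ of earlier indices is closed under lowering entries, and $j_r\leq x_r$ for $j\in J$. The set $L$ consists of all $k\prec x$. Let $o$ be its least element.

Any $j\in J\setminus L$ can be joined to $(1,\dots,1)$ in $J\setminus L$, by lowering first the $r$th entry and then the others. For $k\in L\setminus\{o\}$, the vector $v_k-v_o$ is adjacent to $v_{o-\epsilon_r}$ if $k_r=x_r$, and to $v_{k-\epsilon_r}$ otherwise. These indices have $r$th entry $x_r-2$, so they are not in $L$. Thus $C$ is connected. It is complete by \eqref{eq:cube}, applied to three coordinates other than $r$.
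\end{proof}

\subsection{The hyperplane at infinity}
The definitions of $\Delta$ and $\St$ also make sense for the group $\Pi$, once it has a quadratic refinement.

\begin{proposition}\label{prop:inf}
The function $q$ descends to $\Pi$, the set of vanishing classes is $\Delta(\Pi)$, and there is a surjection $\St(\Pi)\to Q$ taking $t_v$ to the image of any meridian of class $v$.
\end{proposition}
\begin{proof}
Let $R=\Ker(V\to H_n(X;\Z))$, which is the radical of $V$. Let $R_1\leq R$ be the subgroup of those $r$ with $q(r)=0$ and $t_{v+r}=t_v$ in $Q$. By transitivity, this equation holds for all $v\in\Delta(V)$ if it holds for one. Acting on $\Pi$ shows that $R_1\leq\Ker(V\to\Pi)$, which has index $d$ in $R$. It suffices to prove that $R_1$ has index at most $d$.

By Lemma \ref{lem:normal} we have $\gamma\cdot t_v=t_{\gamma v}$ in $Q$ for all $\gamma\in\Mon^\circ$. Given $\gamma$, choose a word $w$ in the $\sigma_i$ with the same image in $\Mon$, and put $\kappa=w^{-1}\gamma$. Then $\kappa v\in v+R$ and $t_{\kappa v}=t_v$ for all $v\in\Delta(V)$. So $(\kappa-1)V\subset R_1$. As $w$ fixes $R$, we get $(\gamma-1)R\subset R_1$.

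The Gysin sequence identifies $R$ with the cokernel of $H_{n+1}(X;\Z)\to H_{n-1}(X_\infty;\Z)$. The group $\Mon^\circ$ acts on it through the full monodromy group of $X_\infty$. Each vanishing cycle $\delta$ of $X_\infty$ is adjacent to another, since $d\geq3$, so the reflection in $\delta$ shows that $\delta\in R_1$. The vanishing cycles generate the kernel of $H_{n-1}(X_\infty;\Z)\to H_{n-1}(\CP^n;\Z)=\Z$, and the image of $H_{n+1}(X;\Z)$ in this $\Z$ is $d\Z$. So $R/R_1$ has order at most $d$.
\end{proof}

\section{The central kernel}\label{sec:centre}

Let $K$ be the kernel of the action of $\St(\Pi)$ on $\Pi$. It is central. The goal of this section is to show that it is generated by $z$, $y$ and $\rho$, where $z$ and $y$ now denote the corresponding words in the $t_{w_i}$ for the chain $w_1,\dots,w_4$.

Choose a splitting $\Pi=M\oplus\Z/d\{\eta\}$ with $M$ containing this chain. If $d$ is odd then $q(\eta)=0$. If $d$ is even then $q(\eta)=1$, because in that case $\Mon$ surjects onto $\Sp(H_n(X;\Z))$ \cite{Bea} and so preserves no quadratic refinement on it. Put
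$$U:=M\oplus\Z r\ \subset\ \widehat U:=M\oplus\langle r,f\rangle,\qquad q(r)=q(\eta),\quad q(f)=0,\quad\ip rf=1.$$
Sending $r$ to $\eta$ gives a surjection $\St(U)\to\St(\Pi)$.

We will use two invariants. Let $\ell$ be the homomorphism to $\Z$ with $\ell(t_v)=1$. Sending $t_v$ to the path of maps $x\mapsto x+\theta\ip vx v$, $0\leq\theta\leq1$, defines a homomorphism to the universal cover of $\Sp(M\otimes\mathbb R)$. On elements acting trivially on $M$ its value is an integer $\omega$. With a suitable sign convention,
\begin{equation}\label{eq:inv}
(\ell,\omega)(z)=(12,1),\qquad(\ell,\omega)(y)=(40,4).
\end{equation}
To see this, conjugate the product of the twists along the chain to the product of the odd ones followed by the even ones. Diagonalising the adjacency matrix splits the resulting path into planes. It rotates through $\pi/3$ for $A_2$, and through $\pi/5$ and $3\pi/5$ for $A_4$, always in the same sense.

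\subsection{Reduction to braid groups}

\begin{proposition}\label{prop:K}
The kernel of the action of $\St(U)$ on $\widehat U$ is generated by $z$ and $y$.
\end{proposition}

\begin{proof}[Proof for $d$ odd]
By Lemma \ref{lem:rad} (ii) it suffices to show that $G:=\St(M)/\langle z,y\rangle$ acts faithfully on $M$.

We first show that $M\cong A_{2g}$. The monodromy $h$ of the Fermat singularity acts on $\Pi/\langle\eta\rangle\cong M$ preserving $q$. Its eigenvalues there are the nontrivial $d$th roots of unity, each with the odd multiplicity $k=((d-1)^{n+1}-1)/d$ \cite{Pham}. Over $\Z_{(2)}$ put $\beta(x,x'):=\ip{(1-h)^{-1}x}{x'}$. Then $\beta(x,x)$ is an $h$-invariant quadratic refinement modulo $2$, and it equals $q$ because $1-h$ is invertible modulo $2$. The symmetrisation of $\beta$ has determinant $\det(1+h)/\det(1-h)=d^{-k}\equiv d\bmod 8$. So $q$ has Arf invariant $0$ exactly when $d\equiv\pm1\bmod8$ \cite{Lev}. The same criterion applies to $A_{2g}$, with determinant $2g+1\equiv d\bmod 8$. Thus $w_1,\dots,w_4$ extends to a chain $w_1,\dots,w_{2g}$ which is a basis of $M$.

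Let $P\leq G$ be the image of the pure braid group under the resulting map $B_{2g+1}\to G$. By Theorem \ref{thm:BMP}, $P$ maps isomorphically onto the level $2$ subgroup of $\Sp(M)$. We claim that $t_v^2\in P$ for all $v\in\Delta(M)$.

Identify $M/2$ with the even subsets of $\{1,\dots,2g+1\}$. By Theorem \ref{thm:Jan}, each $v\in\Delta(M)$ is in the $B_{2g+1}$-orbit of $u_k:=w_1+w_3+\dots+w_{2k-1}$ for some odd $k\leq g$. The claim is clear for $u_1$. Suppose $k+2\leq g$, put $e:=u_{k+1}$, and let $u$ be $u_k$ or $u_{k+2}$. Then $u-e=\pm w_j$ for some $j$, and $u+e\equiv w_j\bmod2M$. So $t_{u+e}$ is conjugate to $t_{w_j}$ by an element of $P$. As $t_{w_j}$ normalises $P$ and its square lies in $P$, we get
$$\zeta t_u^2=t_{u+e}t_{u-e}\in P.$$
Here $\zeta$ is the same for both choices of $u$, by Lemma \ref{lem:rad} applied to $e^\perp$. The claim follows by induction.

So $P$ is generated by all the $t_v^2$, and is normal. The quotient $G/P$ is a central extension of the orthogonal group of $(M/2,q)$, and is generated by a conjugacy class of involutions. The index $2$ subgroup $\Omega^\pm_{2g}(2)$ is simple with trivial Schur multiplier, as $g\geq5$ \cite{Atlas}. So it lifts to a normal subgroup of $G/P$. The quotient by this is a central extension of $\Z/2$, hence abelian, hence of order $2$. Thus $G/P$ is the orthogonal group, and $G$ acts faithfully.
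\end{proof}

\begin{proof}[Proof for $d$ even]
Let $\cN$ be the subgroup of Lemma \ref{lem:rad} for $e=2r$. The group $\St(U)/\cN$ is generated by elements indexed by the primitive vectors of $M$, and is a central extension of $\Sp(M)$. Its commutator subgroup $\Ker(\ell)$ is therefore a perfect central extension. For $g\geq4$ the universal central extension of $\Sp(M)$ is pulled back from the universal cover of $\Sp(M\otimes\mathbb R)$ (see \cite{FP}). So an element of $\St(U)$ which acts trivially on $M=U/\Z r$ and has $\ell=\omega=0$ lies in $\cN$.

Extend the chain by $w_5:=r-w_1-w_3$, and let $B\leq\St(U)$ be the image of the resulting map from $B_6$. The full twist $D\in B$ acts trivially on $U$ and has $\ell(D)=30$. By \eqref{eq:inv}, the values of $(\ell,\omega)$ on $\langle z,y,D\rangle$ are all pairs with $\ell$ even.

Suppose $\gamma$ acts trivially on $\widehat U$. Then $\ell(\gamma)$ is even, as its parity is the Dickson invariant of the action on $\widehat U/2$. So $\gamma\in\gamma'\langle z,y,D\rangle$ for some $\gamma'\in\cN$ acting trivially on $U$. An element of $\cN$ lying over $m+kr$, with $m\in M$, acts on $U$ by $x\mapsto x+2\ip mx r$. So by Lemma \ref{lem:rad} (i), $\gamma'$ lies in the group generated by $\zeta$ and $X_{w_1}X_{w_3}X_{w_5}$. These lie in $B$, because $w_i\pm2r$ is in the $B_6$-orbit of $w_i$ by Theorem \ref{thm:Jan}. Hence $\gamma\in B$, and Theorem \ref{thm:BMP} (i) shows that $\gamma\in\langle z,y\rangle$.
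\end{proof}

\subsection{The Lefschetz pencil}
Choose a Lefschetz pencil containing $X$ and another smooth fibre $X'$. It has $N=(n+2)(d-1)^{n+1}$ singular fibres. Cut its base into $N$ lunes, each containing one critical value, by arcs $\gamma_0,\gamma_1,\dots,\gamma_N=\gamma_0$ from $X$ to $X'$. Number them so that going out along $\gamma_i$ and back along $\gamma_{i-1}$ is a meridian $\tau_i$, and let $p_i\in\Pi$ be its class. Composing loops from right to left we have $\tau_1\cdots\tau_N=1$, so $\rho:=t_{p_1}\cdots t_{p_N}$ lies in $K$. The group $\St(\Pi)$ acts on $\widehat U/d\widehat U$.

\begin{lemma}\label{lem:pencil}
In $\widehat U/d\widehat U$ we have $\rho f=f\pm r$.
\end{lemma}
\begin{proof}
Let $\phi:=\ip-f:\Pi\to\Z/d$, so that $\phi(\eta)=1$. Telescoping gives
\begin{equation}\label{eq:tel}
\rho f-f=\sum_i\phi(p_i)\,T_{p_1}\cdots T_{p_{i-1}}p_i\ \in\ \Pi/d\Pi.
\end{equation}
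Let $b:Y\to\CP^{n+1}$ be the total space of the pencil. The $i$th lune carries a thimble $D_i$ with boundary in $X$ and a thimble $D_i'$ with boundary in $X'$. Orient them so that they correspond under transport along $\gamma_{i-1}$. The $D_i'$ form a basis of $H_{n+1}(Y\setminus X,X')$. We have $D_i\cap D_j'=\emptyset$ for $i\neq j$, while $D_i$ and $D_i'$ meet transversally in the critical point. The sign of this intersection is computed in a local model which does not depend on $i$.

Regard $\phi$ as a class in $H^{n+1}(\CP^{n+1},X;\Z/d)$, and let $\xi\in H_{n+1}(Y\setminus X;\Z/d)$ be dual to $b^*\phi$. Intersecting with the $D_i$ shows that $\xi=\pm\sum_i\phi(p_i)D_i'$ relative to $X'$. As $b$ has degree one and $\phi(\eta)=1$, the class $b_*\xi$ is that of a linear subspace. So $\sum_i\phi(p_i)\,b_*D_i'=\pm\eta$ in $H_{n+1}(\CP^{n+1},X';\Z/d)$. Transport along $\gamma_0$ takes $b_*D_i'$ to $T_{p_1}\cdots T_{p_{i-1}}p_i$, so \eqref{eq:tel} equals $\pm\eta$.
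\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
By the Zariski--van Kampen theorem, $\Mon$ is generated by the $\tau_i$, subject to $\tau_1\cdots\tau_N=1$ and to relations of the form $w\tau_jw^{-1}=\tau_i$. For each of the latter, acting on $\Pi$ shows that $wp_j=\pm p_i$, so the relation holds in $\St(\Pi)$. We obtain a homomorphism $\Mon\to\St(\Pi)/\langle\rho\rangle$. The class of $a_0$ is $\pm(w_3+v_1-v_2)$, which is orthogonal to those of $a_1$ and $a_4$. So this homomorphism factors through $Q$, and it is inverse to the map of Proposition \ref{prop:inf}. This proves (i).

For (ii) we must show that $\rho$ generates $K/\langle z,y\rangle$. By Proposition \ref{prop:K}, $\Gamma:=\St(U)/\langle z,y\rangle$ is a group of isometries of $\widehat U$ fixing $r$. Use the notation $E(w,k)$ with $e=r$, now with no condition on the parity of $k$. The elements of $\Gamma$ acting trivially on $\Pi$ have the form $E(dm,k)$ with $m\in M$.

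For $v\in\Delta(M)$ the element $t_{v+dr}t_v^{-1}$ acts as $E(dv,d^2)$, and is trivial in $\St(\Pi)$. Products of such elements realise every $m$, always have $d\mid k$, and include $E(0,2d^2)$. So $K/\langle z,y\rangle$ is a quotient of the cyclic group
$$\{k\in\Z:E(0,k)\in\Gamma\}/2d^2\Z.$$
If $d$ is odd then all these $k$ are even, as $\Gamma$ preserves $q$. So for every $d$, each prime factor of the order of this group divides $d$. By Lemma \ref{lem:pencil}, $\rho$ is represented by some $k\equiv\pm1\bmod d$, which is therefore a generator.\qed

\section{Proof of Theorem \ref{thm:A}: passing to diffeomorphisms}\label{sec:proof}

\subsection{Part (i)}
As $X$ is simply connected and $n\geq3$, the Whitney trick makes two vanishing spheres with orthogonal classes disjoint after a smooth isotopy. Their Dehn twists then commute. So $\alpha$ factors through $Q$. By Theorem \ref{thm:B}, the image of $\Ker(\alpha)$ in $Q$ lies in the central subgroup $\langle z,y\rangle=\langle z,yz^{-3}\rangle$. Part (i) thus follows from the next lemma, whose first formula for $n=3$ is due to Krylov \cite{Kry}.

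\begin{lemma}
We have $\alpha(z)=\Sigma_{\mathrm{Milnor}}^{\pm1}$ and $\alpha(y)=\alpha(z)^3$.
\end{lemma}
\begin{proof}
Extend $w_1,\dots,w_4$ to a chain of length $6$ in $M$, and choose meridians with these classes. By the Whitney trick we may arrange that consecutive vanishing spheres meet once and the others are disjoint. After an isotopy near the intersection points their neighbourhoods form the standard plumbing $W$, with the standard Dehn twists $\delta_1,\dots,\delta_6$. The manifold $W$ is the Milnor fibre of the $A_6$-singularity, and is diffeomorphic to $\#^3(S^n\times S^n)$ with an open disc removed.

The $\delta_i$ preserve the stable framing of the Milnor fibre. For odd $n$, a mapping class of $W$ relative to its boundary which acts trivially on homology and preserves a stable framing lies in $\Theta_{2n+1}$ (by Kreck's classification \cite{Kre}; see \cite{Kra}). So $\Sigma_k:=(\delta_1\cdots\delta_{k-1})^{2k}$ lies in $\Theta_{2n+1}$ for $k=3,5$. It gives $\alpha(z)$ for $k=3$ and $\alpha(y)$ for $k=5$.

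The open book with page $W$ and monodromy $\delta_1\cdots\delta_6$ is $S^{2n+1}$. So, up to an overall choice of orientation, $\Sigma_k$ is the open book with monodromy $(\delta_1\cdots\delta_{k-1})^{2k+1}\delta_k\cdots\delta_6$. This is an iterated stabilisation of the open book whose page is the $A_{k-1}$ Milnor fibre and whose monodromy is $(\delta_1\cdots\delta_{k-1})^{2k+1}$. The latter is the link of
$$z_1^2+\dots+z_n^2+z_{n+1}^k+z_{n+2}^{2k+1}.$$
By Brieskorn \cite{Bri} this link bounds a parallelisable manifold of signature $\pm(k^2-1)$, with a sign depending only on $n$. The signatures for $k=3,5$ are $\pm8$ and $\pm24$.
\end{proof}

\subsection{Part (ii)}
Suppose that elements $a$ and $a'$ of a group both braid with $b$, and that $\kappa:=a'a^{-1}$ commutes with $b$. Then $\kappa ab\kappa a=b\kappa ab=\kappa aba$, so $\kappa=1$.

Work modulo the two elements in (ii). The elements $a_4$ and $a_0a_4a_0^{-1}$ braid with $b_4$, and $[a_0,a_4]=(yz^{-3})^{-1}$ commutes with $b_4$. So $[a_0,a_4]=1$ and $yz^{-3}=1$.

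The element $b_3$ braids with $a_0$, because its conjugate by $(ca_2a_3c)^{-1}$ is $(b_3a_3)c(b_3a_3)^{-1}$, which braids with $a_1$. It commutes with $a_1$, so it also braids with $a_1a_0a_1^{-1}$. It commutes with $[a_1,a_0]=z^{-\nu}$. So $[a_1,a_0]=1$ and $z^\nu=1$, and (ii) follows from (i).

\subsection{Part (iii)}
The image $K_\alpha$ of $\Ker(\alpha)$ in $Q$ is central, so it would be cyclic if $\Ker(\alpha)$ were the normal closure of one element. By \eqref{eq:inv}, $z$ and $y$ generate a copy of $\Z^2$ in $\St(\Pi)$. So the subgroup they generate in $Q=\St(\Pi)/\langle\rho\rangle$ is infinite, and $K_\alpha$ has finite index in it. It remains to find a nontrivial torsion element of $K_\alpha$.

Let $\delta$ be the loop of hypersurfaces $e^{i\theta}z_0^d+z_1^d+\dots+z_{n+1}^d=0$. It is a product of $(d-1)^{n+1}$ meridians, and we lift it to $\St(\Pi)$ as this word. The loop $\delta^d$ is the orbit of $X$ under a loop in $\mathrm{PGL}_{n+2}(\mathbb C)$. So it lies in $\Ker(\alpha)$ and has finite order in $\Mon$. Suppose that it is trivial in $Q$, so that $\delta^d=\rho^j$ in $\St(\Pi)$. Applying $\ell$ gives $d=(n+2)j$.

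The loop $\delta$ acts on $\Pi$ as the automorphism $h$ of $X$ which multiplies $z_0$ by a primitive $d$th root of unity. The operator $\Lambda:=1+h+\dots+h^{d-1}$ vanishes on $H_n(X;\Z)$, so it maps $\Pi$ to $\Z/d\{\eta\}$. It is invariant under rescaling coordinates by $d$th roots of unity and under exchanging $z_1$ and $z_2$, since these commute with $h$ and fix $\eta$. By \cite{Pham}, $V$ is generated over the group of such rescalings by one cycle, whose sign is reversed by the exchange. Hence $2\Lambda=0$.

Now Lemma \ref{lem:pencil} gives
$$\pm jr=\delta^df-f=\Lambda(\delta f-f)\quad\text{in }\widehat U/d\widehat U,$$
so $d$ divides $2j$. This contradicts $0<2j<d$.\qed

\begin{remark}
Theorem \ref{thm:B} also describes the kernel studied by Carlson and Toledo. Choose meridians $\tau$ and $\tau'$ of classes $v$ and $v+\eta$ if $d$ is odd, or $v$ and $v+2\eta$ if $d$ is even. The conjugates of $\tau'\tau^{-1}$ generate all isometries of $(\Pi,q)$ which fix $\eta$ and act trivially on $H_n(X;\Z)$. So the kernel of $\Mon\to\Aut(H_n(X;\Z))$ is the normal closure of $[a_1,a_0]$, $[a_0,a_4]$, $z$, $y$ and $\tau'\tau^{-1}$.
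\end{remark}

\end{document}
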